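\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\HPC}{\mathsf{HPC}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\pmax}{\mathbb{P}_{\mathrm{max}}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
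\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\less}{\mathord{<}}
\newcommand{\restrict}{\mathord{\upharpoonright}}

\title{The Proper Forcing Axiom in $\pmax$ extensions of Chang models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Proper Forcing Axiom holds after forcing over a minimal Nairian model with $\pmax$ followed by the Blue-Larson-Sargsyan iteration for the Axiom of Choice. It follows that $\PFA$ is consistent relative to a Woodin limit of Woodin cardinals.
\end{abstract}

\section{Introduction}

A Nairian model is a variant of the Chang model, generated inside a model of determinacy by an initial segment of $\HOD$ and countable sequences of ordinals. Larson and Sargsyan \cite{LS}, building on \cite{CLSSSZ}, forced over a model of this kind with Woodin's partial order $\pmax$. From a Woodin limit of Woodin cardinals they obtained a model of $\ZFC$ in which $\square(\omega_3,\omega)$ and $\square(\omega_4,\omega)$ fail. Blue, Larson and Sargsyan extended this to any finite number of the $\omega_n$'s \cite{BLS1}, and then to all ordinals of cofinality greater than $\omega_1$ \cite{BLS2}. These failures of square are all consequences of the Proper Forcing Axiom ($\PFA$). We show that $\PFA$ itself holds in the model of \cite{BLS2} (see Theorem \ref{main}), which gives the following.

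\begin{theorem}\label{weakmain}
If $\ZFC$ is consistent with the existence of a Woodin limit of Woodin cardinals, then $\ZFC+\PFA+\MM^{++}(\mathfrak{c})$ is consistent.
\end{theorem}

Baumgartner \cite{Baumgartner} proved $\PFA$ consistent from a supercompact cardinal, and this hypothesis has been conjectured to be optimal. The conjecture is discussed in \cite{BLS2}, where the possibility of a much smaller upper bound is raised. Viale and Weiss \cite{VW} showed that a strongly compact cardinal is needed to force $\PFA$ by a standard iteration over a model of $\ZFC$; our model is not obtained in that way. The forcing axioms previously obtained over models of determinacy are, as far as we know, restricted in size. They include Woodin's $\MM^{++}(\mathfrak{c})$ \cite{Woodin} and the Strong Reflection Principle for $\omega_3$, due to Blue, Sargsyan and Trang (as reported in \cite{MS}).

A superstrong cardinal yields a set model of $\ZFC$ with a Woodin limit of Woodin cardinals, so Theorem \ref{weakmain} refutes the conjecture.

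\begin{corollary}
The theory $\ZFC$ + ``there is a superstrong cardinal'' proves the consistency of $\ZFC+\PFA$. Hence, if supercompact cardinals are consistent, they have strictly greater consistency strength than $\PFA$.
\end{corollary}

The results we quote are collected in Subsections \ref{nairianssec}--\ref{pmaxssec}. In particular, the consistency of the ground model is quoted, as it is in \cite{LS,BLS2}. What is new here is Lemma \ref{extlem} and its use in Section \ref{chainsec}. We do not obtain Martin's Maximum; see Section \ref{furthersec}.

\subsection{Proper forcing and square principles}

We need a formulation of $\PFA$ that makes sense without Choice (compare \cite{AK}). Given a partial order $\bbP$ and a set $Z$, a condition is $Z$-\emph{generic} if $D\cap Z$ is predense below it for each dense $D\subseteq\bbP$ in $Z$.

\begin{definition}
A partial order $\bbP$ is \emph{proper} if there are a transitive set $A\supseteq\wp(\bbP)\cup\{\bbP\}$ and a $y\in A$ such that, for each countable $Z\prec(A,\in)$ with $\bbP,y\in Z$, every condition in $Z$ has a $Z$-generic extension. We call $(A,y)$ a \emph{witness} for $\bbP$.

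$\PFA$ is the statement that for each proper $\bbP$ and each sequence $\langle D_\zeta:\zeta<\omega_1\rangle$ of dense open subsets of $\bbP$, there is a function from $\omega_1$ to $\bbP$ whose range is directed and meets each $D_\zeta$.
\end{definition}

In $\ZFC$ these are equivalent to the usual definitions. In $\ZF+\DC$, the usual argument shows that $\omega_1$ remains regular after proper forcing.

\begin{lemma}[$\ZF$]\label{properlem}
Every $\sigma$-closed partial order is proper. If $\bbP$ is proper and forces that $\dot\bbQ$ is proper, then $\bbP*\dot\bbQ$ is proper.
\end{lemma}

\begin{proof}
For the first part, use an enumeration of $Z$ to build a descending sequence in $Z$ meeting each dense set in $Z$.

For the second, fix a witness $(A,y)$ for $\bbP$. Fix a set $X$ of triples $(p,\dot B,\dot w)$, whose first coordinates are dense in $\bbP$, such that $p$ forces $(\dot B,\dot w)$ to be a witness for $\dot\bbQ$. Let $\rho$ be a large limit ordinal. Let $Z\prec V_\rho$ be countable and contain these objects and the forcing relation for first order statements about the structures $\dot B$. Given $(p,\dot q)\in Z$, we may strengthen $p$ so that $(p,\dot B,\dot w)\in X\cap Z$ for some $\dot B,\dot w$. Since $Z\cap A\prec A$, there is a $Z$-generic $p'\le p$.

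Let $K$ be a generic filter containing $p'$. For each existential statement about $\dot B$ with parameters named in $Z$, the conditions which refute it or name a witness to it form a dense set in $Z$. Hence $Z[K]\cap\dot B^K\prec\dot B^K$, and $\dot q^K$ has a $Z[K]$-generic extension. If $p''\le p'$ forces that $\dot q'$ is such an extension, then $(p'',\dot q')$ is $Z$-generic.
\end{proof}

The principle $\square(\gamma,\delta)$ asserts that there are nonempty families $\mathcal{C}_\alpha$ $(\alpha<\gamma)$, each consisting of at most $\delta$ many clubs in $\alpha$, which cohere and have no thread. Here coherence means that $C\cap\beta\in\mathcal{C}_\beta$ whenever $C\in\mathcal{C}_\alpha$ and $\beta<\alpha$ is a limit point of $C$. A thread is a club $E\subseteq\gamma$ with $E\cap\alpha\in\mathcal{C}_\alpha$ for all limit points $\alpha<\gamma$ of $E$.

By Todorcevic's argument \cite{Todorcevic}, $\PFA$ implies $\neg\square(\gamma,\omega_1)$ whenever $\gamma$ has cofinality at least $\omega_2$. The results of \cite{LS,BLS2} have $\omega$ in place of $\omega_1$, and the case of $\omega_1$ is left open in \cite{LS}. Theorem \ref{weakmain} settles it.

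\begin{corollary}
Relative to a Woodin limit of Woodin cardinals, it is consistent with $\ZFC+\aleph_2^{\omega}=\aleph_2$ that $\square(\gamma,\omega_1)$ fails for every $\gamma$ of cofinality at least $\omega_2$.
\end{corollary}

At $\omega_3$ no more is possible in our model, since $2^{\aleph_1}=\aleph_2$ implies $\square(\omega_3,\omega_2)$.

\subsection{Nairian models}\label{nairianssec}

As in \cite{LS}, $\ddagger$ denotes the theory $\ZF+\mathsf{AD}_{\bbR}+V=L(\wp(\bbR))+{}$``$\Theta$ is regular''. It implies $\DC$ and $\mathsf{AD}^+$, and that all sets of reals are Suslin. We write $\HPC$ for Steel's Hod Pair Capturing hypothesis \cite{Steel}.

Let $\cH$ be a definable class of pairs of ordinals coding $\HOD$, as in \cite{LS,BLS1}. The \emph{Nairian model at} $\xi$ is
\[N=L_\xi\Big(\cH,\bigcup_{\beta<\xi}\beta^\omega\Big).\]
Each element of $N$ is definable over a level of $N$ from an initial segment of $\cH$ and one $\omega$-sequence of ordinals. Minimal Nairian models are defined in \cite[Definition 1.1]{BLS2}. We use only the following two theorems about them. For the first, see the introductions of \cite{BLS2} and \cite{MS}.

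\begin{theorem}[Sargsyan]\label{inputthrm}
The theory $\ddagger+\HPC$ + ``there is a minimal Nairian model'' is consistent relative to a Woodin limit of Woodin cardinals.
\end{theorem}

The second combines Definition 1.1, Theorems 1.3(11) and 8.7, and Section 2 of \cite{BLS2}.

\begin{theorem}[Blue-Larson-Sargsyan]\label{blsthrm}
Assume $\ddagger+\HPC$. Let $N$ be a minimal Nairian model, of height $\xi$, and let $G\subseteq\pmax$ be $V$-generic.
\begin{enumerate}
\item $N\models\ZF$, $\xi<\Theta$ is inaccessible in $\HOD$, and $V_\xi^{\HOD}\subseteq N$.
\item\label{closure} For each $b\in N[G]$, every function from $\omega_1$ to $b$ in $V[G]$ is in $N[G]$.
\item\label{choice} In $N[G]$ there is a class-length iteration $\bbQ$, whose initial segments $\bbQ_\gamma$ are $\less\omega_2$-directed closed sets, such that for $N[G]$-generic $H\subseteq\bbQ$ the model $N[G][H]=\bigcup_{\gamma<\xi}N[G][H_\gamma]$ satisfies $\ZFC+\MM^{++}(\mathfrak{c})$.
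\end{enumerate}
\end{theorem}

Each nonempty element of $N$ is a surjective image in $N$ of some $\beta^\omega$. By countable choice in $V$, then, $N$ contains every countable subset of each of its elements.

\subsection{Hod pairs}\label{hodssec}

By a hod pair we mean a countable least branch hod pair in the sense of \cite{Steel}. Iterations are countable and do not drop on their main branches. We write $\HC$ for the set of hereditarily countable sets.

\begin{theorem}[Steel, Siskind-Steel, Schlutzenberg]\label{hodthrm}
Assume $\ddagger+\HPC$, and let $\xi<\Theta$. There are a hod pair $(\cP,\Sigma)$ with $\cP\models\ZFC$ and ordinals $\delta<\lambda<\delta^*$ such that, in $\cP$, $\delta$ and $\delta^*$ are Woodin and $\lambda$ is the supremum of an $\omega$-sequence of Woodin cardinals, and such that the following hold.
\begin{enumerate}
\item Each iterate $\cQ$ of $\cP|\delta$ has a tail strategy $\Sigma_\cQ$ which does not depend on how $\cQ$ was reached. Write $\cQ\preceq\cR$ if $\cR$ is a $\Sigma_\cQ$-iterate of $\cQ$. In this case $\cR$ is reached by a single normal tree, and the iteration map $\pi_{\cQ,\cR}$ depends only on $\cQ$ and $\cR$. The order $\preceq$ is directed.
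\item\label{limits} The direct limit of a $\preceq$-increasing $\omega$-sequence is an iterate of each of its terms, and the direct limit maps are the iteration maps.
\item\label{limit} The direct limit $\cM$ of all iterates of $\cP|\delta$ has universe $V_\theta^{\HOD}$ for some $\theta\in(\xi,\Theta)$. We write $\pi_\cQ\colon\cQ\to\cM$ for the direct limit map.
\item\label{lifts} An iteration from $\cP|\delta$ to $\cQ$ can be applied to $\cP$. Its last model $\cQ^+$, a \emph{lift} of $\cQ$, has a tail strategy which restricts to $\Sigma_\cQ$. Iterating $\cQ^+$ above the height of $\cQ$ does not change this restriction. If $\cQ\preceq\cR$, then $\pi_{\cQ,\cR}$ extends to an iteration map from $\cQ^+$ to a lift of $\cR$.
\item\label{term} There is a term $\dot\Sigma\in\cP$ with the following property. If $i\colon\cP\to\cS$ is an iteration map, $i(\delta)\le\mu<i(\delta^*)$ and $g\subseteq\Col(\omega,\mu)$ is $\cS$-generic, then $i(\dot\Sigma)^g$ is the restriction to $\HC^{\cS[g]}$ of the tail strategy of $\cS|i(\delta)$.
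\end{enumerate}
\end{theorem}

Items (1) and (\ref{limits}) come from comparison \cite[Chapter 9]{Steel} and full normalization \cite{SS,Schlutzenberg}; see also the summary in \cite[Section 2.1]{GMS}. Item (\ref{lifts}) follows from (1) and the definition of a hod pair, and item (\ref{term}) is generic interpretability \cite[Theorem 11.1.1]{Steel}. Item (\ref{limit}) is the $\HOD$ analysis \cite[Chapter 11]{Steel}, by which successor members of the Solovay sequence are cutpoint Woodin cardinals of $\HOD$. One takes $\theta=\theta_{\alpha+1}>\xi$ and lets $(\cP,\Sigma)$ be a pair whose direct limit is $\HOD$ cut at $\theta_{\alpha+\omega+2}$.

\subsection{$\pmax$}\label{pmaxssec}

We recall the facts about $\pmax$ that we need, for $V\models\ddagger$. They are due to Woodin \cite[Chapters 4 and 9]{Woodin}; see also \cite{LarsonHB}.
\begin{itemize}
\item A condition has the form $p=\langle(M_p,I_p),a_p\rangle$. Here $M_p$ is a countable transitive model of $\mathsf{MA}_{\aleph_1}$ and a fragment of $\ZFC$ that includes $\DC_{\aleph_1}$, $I_p$ is a normal uniform ideal on $\omega_1$ in $M_p$, and $(M_p,I_p)$ is iterable. The set $a_p\in M_p$ is a subset of $\omega_1^{M_p}$ such that $\omega_1^{L[a_p,x]}=\omega_1^{M_p}$ for some real $x\in M_p$.
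\item $q<p$ if $p$ is countable in $M_q$ and $M_q$ contains an iteration $j\colon(M_p,I_p)\to(M^*,I^*)$ with $j(a_p)=a_q$ and $I^*=I_q\cap M^*$. This iteration is unique, and we call it $j_{p,q}$. If $r<q<p$, then $j_{q,r}$ sends the iteration $j_{p,q}$ to $j_{p,r}$, which extends it.
\item $\pmax$ is $\sigma$-closed, and $V[G]\models\DC_{\aleph_2}$ for generic $G$.
\item For $p\in G$, the iterations $j_{p,q}$ with $q<p$ in $G$ have as their union an iteration $j_{p,G}$ of length $\omega_1$. If $s\in\wp(\omega_1)^{M_p}\setminus I_p$, then $j_{p,G}(s)$ is stationary in $V[G]$.
\item For each $A\subseteq\bbR$ there is a pair $(M,I)$ as in the first item which is \emph{correct for} $A$. By this we mean that $A\cap M\in M$, that $(\HC^M,\in,A\cap M)\prec(\HC,\in,A)$, and that $j(A\cap M)=A\cap M^*$ for every iteration $j\colon(M,I)\to(M^*,I^*)$.
\end{itemize}

We can now state the main theorem. With Theorem \ref{inputthrm} it gives Theorem \ref{weakmain}.

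\begin{theorem}\label{main}
Assume $\ddagger+\HPC$, and let $N$ be a minimal Nairian model. Let $G\subseteq\pmax$ be $V$-generic, and let $H$ be $N[G]$-generic for the iteration $\bbQ$ of Theorem \ref{blsthrm}. Then
\[N[G][H]\models\ZFC+\PFA+\MM^{++}(\mathfrak{c}).\]
\end{theorem}

From now on $V\models\ddagger+\HPC$, $N$ is a minimal Nairian model of height $\xi$, and $\cP$, $\delta$, $\lambda$ and $\cM$ are as in Theorem \ref{hodthrm}. Unless indicated otherwise, $\omega_1$ means $\omega_1^V$.

\section{Reducing to $\PFA$ in $N[G]$}

The following lemma is the standard preservation argument for directed closed forcing (see \cite{LarsonSep}).

\begin{lemma}\label{reducelem}
If $N[G]\models\PFA$, then $N[G][H]\models\PFA$.
\end{lemma}

\begin{proof}
Suppose that $\bbP$ and $\langle D_\zeta:\zeta<\omega_1\rangle$ refute $\PFA$ in $N[G][H]$, and let $(A,y)$ be a witness for $\bbP$ there. All of these objects lie in some $N[G][H_\gamma]$. In that model $(A,y)$ is still a witness, and $\bbP$ and the $D_\zeta$'s still refute $\PFA$. Let $q\in H_\gamma$ force this of names $\dot\bbP$ and $\dot D_\zeta$.

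By Lemma \ref{properlem}, $(\bbQ_\gamma\restrict q)*\dot\bbP$ is proper in $N[G]$. So $N[G]$ has a sequence $\langle(q_\nu,\dot r_\nu):\nu<\omega_1\rangle$ with directed range such that for each $\zeta$ some $q_\nu$ forces $\dot r_\nu\in\dot D_\zeta$. A lower bound for the $q_\nu$'s forces that the $\dot r_\nu$'s form a directed set meeting each $\dot D_\zeta$, contrary to the choice of $q$.
\end{proof}

It remains to prove that $\pmax$ forces $\PFA$ over $N$. We assume for the rest of the proof that it does not.

We cannot simply apply $\MM^{++}(\mathfrak{c})$ in $V[G]$, since a proper forcing of $N[G]$ need not remain proper there. Instead we build the required filter from countable approximations, which we call \emph{nodes}. A node consists of an iterate of $\cP|\delta$ and a generic filter over it. There are three steps.
\begin{itemize}
\item Increasing $\omega$-sequences of nodes have suprema (Lemma \ref{unionlem}).
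\item If a node cannot be extended in a prescribed way, then one condition in its filter prevents this, over all further iterates (Lemma \ref{transferlem}).
\item By properness, each condition belongs to a node that can be so extended. Hence every node can be extended (Lemma \ref{extlem}).
\end{itemize}
We then build an $\omega_1$-chain of nodes inside a $\pmax$ condition.

\section{Coding counterexamples over $\HOD$}

A \emph{counterexample} is a triple $\tau=(p_\tau,\dot\bbP_\tau,\langle\dot D_{\tau,\zeta}:\zeta<\omega_1\rangle)$ in $N$ such that $p_\tau\in\pmax$ forces over $N$ that $\dot\bbP_\tau$ and the $\dot D_{\tau,\zeta}$'s refute $\PFA$. To avoid naming one, we treat many at once. Let $\beta$ be the least limit ordinal such that $V_\beta^N$ contains a counterexample, and let $T$ be the set of counterexamples in $V_\beta^N$. Let $E$ be the set of tuples $(\tau,p,\dot r,s)$ such that
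\[\tau\in T,\quad p\le p_\tau,\quad\dot r\in V_\beta^N,\quad p\Vdash\dot r\in\dot\bbP_\tau,\quad s\in\wp(\omega_1)^{M_p}\setminus I_p.\]
Fix $\eta<\xi$ and a surjection $d\colon\eta^\omega\to E$ which is definable in $N$ from a parameter in $V_\xi^{\HOD}$. Forcing relations for $\pmax$ are computed in $N$.

\begin{definition}
Let $0<\alpha\le\omega_1$, let $\langle t_\nu:\nu<\alpha\rangle$ be a sequence from $\eta^\omega$, and write $d(t_\nu)=(\tau_\nu,p_\nu,\dot r_\nu,s_\nu)$. The sequence is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] The $\tau_\nu$'s are all equal to a single $\tau$.
\item[(G2)] For all $\nu_0,\nu_1<\alpha$ there is a $\nu<\alpha$ such that $p_\nu<p_{\nu_i}$ and $p_\nu\Vdash\dot r_\nu\le\dot r_{\nu_i}$ for $i=0,1$.
\item[(G3)] For each $\zeta<\alpha$ there is a $\nu<\alpha$ such that $\omega_1^{M_{p_\nu}}>\zeta$ and $p_\nu\Vdash\dot r_\nu\in\dot D_{\tau,\zeta}$.
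\item[(G4)] For each $\nu<\alpha$ and each $s\in\wp(\omega_1)^{M_{p_\nu}}\setminus I_{p_\nu}$ there is a $\nu'<\alpha$ with $p_{\nu'}=p_\nu$ and $s_{\nu'}=s$.
\end{enumerate}
\end{definition}

Let $\bbL\in N$ be the forcing which does the following, in order.
\begin{itemize}
\item Choose some $\tau\in T$.
\item Add a generic $G\subseteq\pmax$ containing $p_\tau$.
\item Add a generic $K\subseteq\dot\bbP_\tau^G$.
\item Force with $Y^{<\omega_1}$ as computed in $N[G][K]$, where $Y$ is the set of $t\in\eta^\omega\cap N$ such that $d(t)=(\tau,p,\dot r,s)$ with $p\in G$ and $\dot r^G\in K$.
\end{itemize}
Then $\bbL$ adds an enumeration $\langle\dot t_\nu:\nu<\omega_1\rangle$ of $Y$, and this sequence is forced to be good. By Theorem \ref{blsthrm}(\ref{closure}) and $\DC$ in $V[G]$, $N[G]$ satisfies $\DC$. So $\omega_1$ is regular in $N[G][K]$ and the last step is $\sigma$-closed. By Lemma \ref{properlem}, the last two steps together form a proper forcing in $N[G]$.

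We make this sequence generic over $\HOD$ using the infinitary form of the Vop\v{e}nka algebra, a device due to Woodin. Fix a regular cardinal $\rho<\xi$ of $\HOD$, above $\eta$ and $\omega_1$, which does not inject into $\wp(\bbL)$ in $N$. Consider the propositional formulas built in $\HOD$ from atoms
\[\mathsf{a}_{\nu,n,\zeta}\qquad(\nu<\omega_1,\ n<\omega,\ \zeta<\eta)\]
by negation and by disjunctions of length less than $\rho$. In an $\bbL$-extension, $\mathsf{a}_{\nu,n,\zeta}$ is \emph{true} if $t_\nu(n)=\zeta$. Let $\bbB$ be the set of formulas which some condition in $\bbL$ forces to be true. Put $b\le b'$ if every condition forcing $b$ forces $b'$. This preorder is ordinal definable, so it belongs to $V_\xi^{\HOD}$. Two of its members are compatible exactly when their conjunction is in $\bbB$.

\begin{lemma}\label{vopenkalem}
If $D\in\HOD$ is dense in $\bbB$, then $\bbL$ forces that some member of $D$ is true.
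\end{lemma}

\begin{proof}
In $\HOD$, fix a maximal antichain $C\subseteq D$ and an enumeration of it. The enumeration is in $N$, and distinct members of $C$ are forced by distinct sets of conditions. Hence $|C|<\rho$ in $\HOD$, and $\neg\bigvee C$ is a formula. If it were in $\bbB$, it would be incompatible with every member of $C$. So $\bigvee C$ is forced.
\end{proof}

Let $z\in\cM$ be a tuple listing $\xi$, $\cH\restrict\xi$, $\eta$, $\bbB$ and the parameter used to define $d$. Let $\cI$ be the set of iterates $\cQ$ of $\cP|\delta$ with $z\in\ran(\pi_\cQ)$. For $\cQ\in\cI$, let $\alpha(\cQ)=\omega_1\cap\ran(\pi_\cQ)$.

\begin{definition}
A \emph{node} is a pair $(\cQ,F)$ such that $\cQ\in\cI$ and $F$ is a filter on $\bbB\cap\ran(\pi_\cQ)$ meeting every dense subset of $\bbB$ in $\ran(\pi_\cQ)$. A node $(\cR,F')$ \emph{extends} $(\cQ,F)$ if $\cQ\preceq\cR$ and $F\subseteq F'$.

The node $(\cQ,F)$ is \emph{good} if $\alpha(\cQ)$ is an ordinal and there is a good sequence $\langle t_\nu:\nu<\alpha(\cQ)\rangle$ such that $\mathsf{a}_{\nu,n,t_\nu(n)}\in F$ for all $\nu<\alpha(\cQ)$ and $n<\omega$. We then call $\alpha(\cQ)$ its \emph{height}.
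\end{definition}

The sequence of a good node is unique. If one good node extends another, then its sequence extends the sequence of the other.

\begin{lemma}\label{unionlem}
Every increasing $\omega$-sequence of good nodes has a common good extension whose height is the supremum of their heights.
\end{lemma}

\begin{proof}
Given $\langle(\cQ_n,F_n):n<\omega\rangle$, let $\cQ$ be the direct limit of the $\cQ_n$'s. By Theorem \ref{hodthrm}(\ref{limits}), $\cQ\in\cI$ and $\ran(\pi_\cQ)=\bigcup_n\ran(\pi_{\cQ_n})$. So $(\cQ,\bigcup_nF_n)$ is a node. Conditions (G1)--(G4) are preserved under increasing unions.
\end{proof}

We next obtain good nodes from elementary submodels. Call $Z$ \emph{suitable} if it is a countable elementary submodel of $V_\Theta$, or of $V_\Theta^{V[G]}$ for a generic $G\subseteq\pmax$, and contains the objects fixed so far, including the maps $\langle\pi_\cQ:\cQ\in\cI\rangle$ and the satisfaction relation of $N$. For suitable $Z$, the set $\cI\cap Z$ is countable and directed. A cofinal $\omega$-chain in it belongs to $V$, as $\pmax$ adds no reals. Let $\cQ_Z\in\cI$ be the direct limit of such a chain. Then $\cQ_Z$ is an iterate of every member of $\cI\cap Z$, and
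\[\ran(\pi_{\cQ_Z})=Z\cap\cM.\]

\begin{lemma}\label{hulllem}
Let $\sigma\prec V_\Theta$ be suitable, and let $\ell$ be a filter on $\bbL\cap\sigma$ meeting every dense subset of $\bbL$ in $\sigma$. Let $F_\ell$ be the set of $b\in\bbB\cap\sigma$ forced by some member of $\ell$. Then $(\cQ_\sigma,F_\ell)$ is a good node of height $\sigma\cap\omega_1$. The $\nu$th term of its sequence is the value that $\ell$ decides for $\dot t_\nu$.
\end{lemma}

\begin{proof}
The set $F_\ell$ is closed under conjunctions and upward closed in $\bbB\cap\sigma$. It is generic by Lemma \ref{vopenkalem}. For each $\nu\in\sigma\cap\omega_1$, some member of $\ell$ forces $\dot t_\nu=\check t_\nu$ for some $t_\nu\in\sigma$, and the corresponding atoms are in $F_\ell$. The full sequence is forced to be good. So for each instance of (G2)--(G4) with parameters in $\sigma$, some member of $\ell$ decides a witnessing index, and that index is in $\sigma$. For (G4), note that $M_{p_\nu}\subseteq\sigma$.
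\end{proof}

\section{Passing between iterates}

\begin{definition}
Given $\nu<\omega_1$, a node $(\cQ,F)$ is $\nu$-\emph{extendible} if it has a good extension $(\cR,F')$ such that $\nu$ and $\alpha(\cQ)$ are elements of $\alpha(\cR)$ and, for some $\nu'<\alpha(\cR)$,
\[p_{\nu'}<p_\nu\quad\text{and}\quad\alpha(\cQ)\in j_{p_\nu,p_{\nu'}}(s_\nu).\]
Here $p_\nu$, $p_{\nu'}$ and $s_\nu$ are taken from the sequence of $(\cR,F')$.
\end{definition}

The next lemma uses the familiar method of computing truth in $V$ inside a symmetric collapse of an iterate. It is applied to Chang models in \cite{CCM,GMS}. What matters for us is that the lemma covers every generic filter over $\cQ$, and not only those arising from Lemma \ref{hulllem}.

\begin{lemma}\label{transferlem}
Suppose that $(\cQ,F)$ is a node, $\nu\in\alpha(\cQ)$, and $(\cQ,F)$ is not $\nu$-extendible. Then there is a $b\in F$ such that no node $(\cR,F')$ with $\cQ\preceq\cR$ and $b\in F'$ is $\nu$-extendible.
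\end{lemma}

\begin{proof}
To begin with, let $(\cQ,F)$ be any node with $\nu\in\alpha(\cQ)$. Write $\bar z$, $\bar\nu$ and $\bar\bbB$ for the preimages of $z$, $\nu$ and $\bbB$ under $\pi_\cQ$, and let $\bar F=\pi_\cQ^{-1}[F]$.

Suppose that $U$ is a transitive model of $\ZFC$, in some generic extension of $V$, which has $\HC^V$ and $\Sigma_\cQ$ as elements. From these two sets and $\bar z$, the model $U$ correctly computes each of the following in turn.
\begin{itemize}
\item The iterates of $\cQ$ in $V$, and the iteration maps between them.
\item Their direct limit $\cM$, the maps $\pi_\cR$ for $\cR\succeq\cQ$, and $z=\pi_\cQ(\bar z)$.
\item The countable subsets of $\cM$ in $V$. These are the sets $\pi_\cR[x]$ for $\cR\succeq\cQ$ and $x\subseteq\cR$ in $\HC^V$.
\item The set $\bigcup_{\beta<\xi}\beta^\omega$ of $V$, and hence the model $N$ and the function $d$.
\item The good nodes $(\cR,F')$ with $\cR\succeq\cQ$, and their sequences.
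\end{itemize}
So there is a single formula $\varphi$ such that, for all such $\cQ$, $F$, $\nu$ and $U$, the node $(\cQ,F)$ is $\nu$-extendible if and only if
\[U\models\varphi(\HC^V,\Sigma_\cQ,\cQ,\bar F,\bar z,\bar\nu).\]

Let $\cQ^+$ be a lift of $\cQ$. Since the height of $\cQ$ is inaccessible in $\cQ^+$, $\bar F$ is $\cQ^+$-generic for $\bar\bbB$. In a $\Col(\omega,\bbR)$-extension of $V$, carry out Woodin's $\bbR$-genericity iteration of $\cQ^+$ (see \cite[Section 7]{OIMT}) at the Woodin cardinals between the images of $\delta$ and $\lambda$. This gives
\[\cQ^+=\cS_0\to\cS_1\to\cdots\to\cS_\omega,\]
where each finite stage is an iteration in $V$ above the height of $\cQ$, and the critical points tend to the image $\lambda_\omega$ of $\lambda$ in $\cS_\omega$. It also gives an $\cS_\omega[\bar F]$-generic $h\subseteq\Col(\omega,\less\lambda_\omega)$ such that
\[\HC^*:=\bigcup_{\mu<\lambda_\omega}\HC^{\cS_\omega[\bar F][h\restrict\mu]}=\HC^V.\]
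The model $\cS_\omega$ is wellfounded, since it embeds into the direct limit of all iterates of $\cQ^+$ in $V$.

Let $\dot\Sigma_\omega$ be the image of $\dot\Sigma$ in $\cS_\omega$. Suppose that $g\in\HC^*$ is $\cS_\omega$-generic for $\Col(\omega,\mu)$, where $\mu<\lambda_\omega$ is at least the height of $\cQ$. For large $n$, $g$ is $\cS_n$-generic and the map $\cS_n\to\cS_\omega$ extends to the extensions by $g$. Items (\ref{lifts}) and (\ref{term}) of Theorem \ref{hodthrm} then show that $\dot\Sigma_\omega^g$ is the restriction of $\Sigma_\cQ$ to $\HC^{\cS_\omega[g]}$. Each element of $\HC^*$ is in $\HC^{\cS_\omega[g]}$ for some such $g$. So $\Sigma_\cQ$ is the union of the sets $\dot\Sigma_\omega^g$.

We may therefore take $U=\cS_\omega[\bar F][h]$. In this model $\HC^V$ and $\Sigma_\cQ$ are defined from $\HC^*$ and the image of $w=(\delta,\cP|\lambda,\dot\Sigma)$. By the homogeneity of the collapse, the truth value of $\varphi$ is decided by the empty condition over $\cS_\omega[\bar F]$. Moreover, the iteration map extends to an elementary embedding from $\cQ^+[\bar F]$ to $\cS_\omega[\bar F]$. Hence there is a single formula $\psi$ such that, for each node $(\cQ,F)$, each $\nu\in\alpha(\cQ)$ and each lift $\cQ^+$,
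\begin{equation}\label{psi}
(\cQ,F)\text{ is $\nu$-extendible}\iff\cQ^+[\bar F]\models\psi(\bar F,\bar z,\bar\nu,w^{\cQ^+}),
\end{equation}
where $w^{\cQ^+}$ is the image of $w$ in $\cQ^+$.

Now suppose that $(\cQ,F)$ is not $\nu$-extendible. Some $\bar b\in\bar F$ forces over $\cQ^+$ that the right side of (\ref{psi}) fails. Let $b=\pi_\cQ(\bar b)$. Given a node $(\cR,F')$ with $\cQ\preceq\cR$ and $b\in F'$, extend $\pi_{\cQ,\cR}$ to an iteration map $i\colon\cQ^+\to\cR^+$. Since $\pi_\cR\circ\pi_{\cQ,\cR}=\pi_\cQ$, the map $i$ sends the parameters in (\ref{psi}) to the corresponding ones for $\cR$, and $i(\bar b)\in\pi_\cR^{-1}[F']$. By elementarity and (\ref{psi}), $(\cR,F')$ is not $\nu$-extendible.
\end{proof}

\section{Extending nodes}

In this section we use properness. As in the usual lifting of generic embeddings through proper forcing, the extension comes from a master condition.

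\begin{lemma}\label{extlem}
Every node $(\cQ,F)$ is $\nu$-extendible for every $\nu\in\alpha(\cQ)$.
\end{lemma}

\begin{proof}
Suppose not, and let $b$ be given by Lemma \ref{transferlem}. We will find a $\nu$-extendible node $(\cQ_0,F_0)$ with $\cQ\preceq\cQ_0$ and $b\in F_0$.

Fix $l_0\in\bbL$ which forces $b$ and decides $\dot t_\nu$. Let $p_\nu$ and $s_\nu$ be the values so decided. Let $G$ be a $V$-generic filter containing the $\pmax$-coordinate of $l_0$. Then $p_\nu\in G$, and $S=j_{p_\nu,G}(s_\nu)$ is stationary in $V[G]$. Let $\bbS\in N[G]$ be the forcing formed by the last two steps of $\bbL$, and let $u\in\bbS$ be the condition given by $l_0$. Fix a witness $(A,y)$ for $\bbS$ in $N[G]$.

Using $\DC_{\aleph_1}$ in $V[G]$, build a continuous $\in$-chain of length $\omega_1$ of suitable submodels of $V_\Theta^{V[G]}$, each containing $\cQ$, $G$, $\bbS$, $u$, $A$ and $y$. Some member $Z$ of this chain has $\alpha=Z\cap\omega_1\in S$. Let $\cQ_0=\cQ_Z$ and $X=Z\cap\cM$. Then $\cQ_0$ and $X$ are in $V$, and
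\[\cQ\preceq\cQ_0,\qquad X=\ran(\pi_{\cQ_0}),\qquad\alpha(\cQ_0)=\alpha.\]

By Theorem \ref{blsthrm}(\ref{closure}), $Z\cap A$ is a countable elementary submodel of $A$ in $N[G]$. So $u$ has a $(Z\cap A)$-generic extension. Force with $\bbS$ below this extension, and let $L$ be the resulting $N$-generic filter on $\bbL$. Then $l_0\in L$, and the following hold in $N[L]$.
\begin{enumerate}
\item[(i)] For each dense $D\subseteq\bbB$ in $X$, some member of $D\cap X$ is true.
\item[(ii)] For some $\nu'<\omega_1$, $p_{\nu'}<p_\nu$ and $\alpha\in j_{p_\nu,p_{\nu'}}(s_\nu)$.
\end{enumerate}
For (i), the conditions in $\bbS$ which force some particular member of $D$ to be true form a dense set, by Lemma \ref{vopenkalem}. This set is in $Z\cap A$, so the generic filter contains one of its elements which is in $Z$. By elementarity, that condition forces a member of $D\cap Z$. Item (ii) holds because $\alpha\in S$ and every member of $G$ below $p_\tau$ appears as some $p_{\nu'}$.

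The sets $X\cap\bbB$ and $X\cap\wp(\bbB)$ are countable subsets of elements of $N$, so they are in $N$. Hence some $l\le l_0$ in $L$ forces (i) over $N$, and decides a $\nu'$ as in (ii) along with $\dot t_{\nu'}$.

Return to $V$. Fix a suitable $\sigma\prec V_\Theta$ containing $l$, $\cQ_0$ and $\nu'$, and a filter $\ell$ as in Lemma \ref{hulllem} with $l\in\ell$. Then $(\cQ_\sigma,F_\ell)$ is a good node with $\cQ_0\preceq\cQ_\sigma$, and its height is greater than $\alpha$ and $\nu'$. Let $F_0=F_\ell\cap X$. This is a filter on $\bbB\cap X$, and it contains $b$. For each dense $D\in X$, the conditions forcing some particular member of $D\cap X$ are dense below $l$, and they form a set in $\sigma$. So $F_0$ meets $D$. Thus $(\cQ_0,F_0)$ is a node, and by (ii) the node $(\cQ_\sigma,F_\ell)$ shows that it is $\nu$-extendible. This contradicts the choice of $b$.
\end{proof}

\section{$\PFA$ in $N[G]$}\label{chainsec}

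We now build a long chain of nodes inside a condition, following the pattern of Woodin's maximality arguments for $\pmax$ \cite{Woodin}.

Good nodes exist by Lemma \ref{hulllem}. Since $\cM$ is a surjective image of $\bbR$, we can fix a surjection $x\mapsto\mathbf{n}_x$ from $\bbR$ onto the set of good nodes. Let $\alpha_x$ be the height of $\mathbf{n}_x$, and let
\[c(x)=\langle(p_\nu,s_\nu):\nu<\alpha_x\rangle\in\HC\]
be read from its sequence. Let $A\subseteq\bbR$ code the relations ``$\mathbf{n}_y$ extends $\mathbf{n}_x$'' and ``$y$ codes $c(x)$''. Fix a pair $(M,I)$ which is correct for $A$. Lemma \ref{unionlem}, Lemma \ref{extlem} for good nodes, and the parts of (G2)--(G4) which concern only $c(x)$ are first order statements about $(\HC,\in,A)$. So they hold in $(\HC^M,\in,A\cap M)$.

Work in $M$, so that $\omega_1$ means $\omega_1^M$. Fix a partition $\langle E_\nu:\nu<\omega_1\rangle$ of $\omega_1$ into $I$-positive sets. Choose reals $\langle x_\iota:\iota<\omega_1\rangle$ coding an increasing sequence of good nodes, as follows, writing $\alpha_\iota$ for $\alpha_{x_\iota}$.
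\begin{itemize}
\item Let $x_0$ be arbitrary.
\item At limit stages use Lemma \ref{unionlem}.
\item If $\iota\in E_\nu$ and $\nu<\alpha_\iota$, let $x_{\iota+1}$ code a witness that the node coded by $x_\iota$ is $\nu$-extendible. Otherwise do the same with $0$ in place of $\nu$.
\end{itemize}
The heights $\alpha_\iota$ are strictly increasing and continuous, so $C=\{\iota:\alpha_\iota=\iota\}$ is club. Let $\langle(p_\nu,s_\nu):\nu<\omega_1\rangle$ be the union of the sequences $c(x_\iota)$, and let $a=\bigcup_{\nu<\omega_1}a_{p_\nu}$. By (G2) and (G3), for each $\nu$ the iterations $j_{p_\nu,p_{\nu'}}$ with $p_{\nu'}<p_\nu$ have as their union an iteration
\[j_\nu\colon(M_{p_\nu},I_{p_\nu})\to(M_\nu^*,I_\nu^*)\]
of length $\omega_1$, and $j_\nu(a_{p_\nu})=a$.

\begin{lemma}\label{correctlem}
In $M$, $I_\nu^*=I\cap M_\nu^*$ for each $\nu<\omega_1$.
\end{lemma}

\begin{proof}
Each member of $I_\nu^*$ is disjoint from a tail of the critical sequence of $j_\nu$. It is therefore nonstationary, and so in $I$.

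For the converse, note first that by construction each set $j_\mu(s_\mu)$ contains $(E_\mu\cap C)\setminus(\mu+1)$, and so is $I$-positive. Now let $S\in\wp(\omega_1)^{M_\nu^*}\setminus I_\nu^*$. For some $\nu'$ with $p_{\nu'}<p_\nu$, we have $S=j_{\nu'}(s)$ for some $s$ which is positive in the last model of $j_{p_\nu,p_{\nu'}}$. By the definition of the order on $\pmax$, $s\notin I_{p_{\nu'}}$. By (G4) there is a $\mu$ with $p_\mu=p_{\nu'}$ and $s_\mu=s$. Then $S=j_\mu(s_\mu)$, so $S\notin I$.
\end{proof}

Return to $V$. Since $j_0(a_{p_0})=a$, there is a real $x\in M$ with $\omega_1^{L[a,x]}=\omega_1^M$. So $q=\langle(M,I),a\rangle$ is a $\pmax$ condition. Let $G$ be a $V$-generic filter containing $q$, and let $j=j_{q,G}\colon M\to M^*$. Write $\langle x_\iota:\iota<\omega_1\rangle$ and $\langle p_\nu:\nu<\omega_1\rangle$ for the images under $j$ of the sequences above, which they extend.

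\begin{lemma}\label{inGlem}
For each $\nu<\omega_1$, $p_\nu\in G$.
\end{lemma}

\begin{proof}
Fix $q'<q$ in $G$ with $\nu<\omega_1^{M_{q'}}$, and let $(M',I')$ be the last model of $j_{q,q'}$. Then $p_\nu$ is countable in $M'$, and it is the $\nu$th term of the image of our sequence under $j_{q,q'}$. By Lemma \ref{correctlem} and elementarity, $M'$ contains an iteration of $(M_{p_\nu},I_{p_\nu})$ which sends $a_{p_\nu}$ to $j_{q,q'}(a)=a_{q'}$, and whose final ideal is the restriction of $I'$ to its last model. Since $I'=I_{q'}\cap M'$, this iteration shows that $q'<p_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $j(A\cap M)=A\cap M^*$. Hence $\langle\mathbf{n}_{x_\iota}:\iota<\omega_1\rangle$ is an increasing sequence of good nodes, and $M^*$ computes each $c(x_\iota)$ correctly. In particular, the heights of these nodes are unbounded in $\omega_1$. The union of their sequences is a good sequence $\langle t_\nu:\nu<\omega_1\rangle$ in $V[G]$. Write $d(t_\nu)=(\tau,p_\nu,\dot r_\nu,s_\nu)$.

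By Lemma \ref{inGlem}, each $p_\nu$ is in $G$, and therefore so is $p_\tau$. By (G2) and (G3), the function $\nu\mapsto\dot r_\nu^G$ maps $\omega_1$ onto a directed subset of $\dot\bbP_\tau^G$ meeting each $\dot D_{\tau,\zeta}^G$. By Theorem \ref{blsthrm}(\ref{closure}), this function is in $N[G]$. That is impossible, as $\tau$ is a counterexample.

So $\pmax$ forces $\PFA$ over $N$. The theorem now follows from Lemma \ref{reducelem} and Theorem \ref{blsthrm}(\ref{choice}).
\end{proof}

\section{Further work}\label{furthersec}

The natural strengthening of Theorem \ref{main} is that $N[G][H]$ satisfies $\MM^{++}$, and we have not been able to prove or refute this. In Lemma \ref{extlem}, properness lets us choose the iterate $\cQ_0$ first and then make the generic filter meet its dense sets. For a forcing that merely preserves stationary sets, the countable submodel would have to be found in the extension, and we do not know that its ordinals can be taken to come from an iterate of $\cP|\delta$. This seems related to Sargsyan's quasi-club conjecture, which is listed as open in \cite{GS}.

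We also do not know whether $\square(\omega_4,\omega_2)$ fails in $N[G][H]$. The exact consistency strength of $\PFA$ remains open. It now lies between the lower bound of \cite{LSA} and the strength of a minimal Nairian model.

\end{document}
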